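\documentclass[twoside,reqno]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{length}

\begin{document}

\title[Minimality problems for the Holmes--Thompson volume]{Three minimality problems for the Holmes--Thompson volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We answer Busemann's question on the minimality of flat discs in normed spaces negatively for the Holmes--Thompson area. For every $n\geq 3$ there is a normed space in which a flat Euclidean $n$-disc has larger area than a smooth graph with the same boundary. The proof deforms the travel time map of plane waves. It also shows that no smooth Finsler manifold of dimension $n\geq3$ is a minimal Finsler filling, and that the volume growth conjecture of Burago and Ivanov for Finsler tori fails in these dimensions.
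\end{abstract}

\maketitle

\section{Introduction}

This paper concerns three questions about volume in Finsler geometry. They ask (1) whether flat discs in normed spaces minimize area, (2) whether a simple manifold has the least volume that its boundary distances allow, and (3) whether balls in a periodic metric grow at least as fast as Euclidean balls. Volume and area are always those of Holmes and Thompson.

For two-dimensional discs and tori all three answers are known to be positive. We show that all three are negative in every dimension $n\geq 3$. The counterexamples are smooth, have multiplicity one, and involve no change of topology.

Our starting point is the observation on which Ilmavirta, Liu and Saksala base their stability estimates \cite[Proposition~6]{ILS}. On a simple manifold, the map that sends a point to its travel times to the boundary is an isometry into a space of functions with the supremum norm. Metrics can therefore be compared through their travel time functions, one source at a time. Embeddings of this kind were used for filling problems earlier by Gromov~\cite{Gromov} and by Burago and Ivanov~\cite{BI02,BI10}. We use the comparison as a method of construction. We deform the travel time functions of a normed space and find a metric of smaller volume for which all of them remain $1$-Lipschitz.

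In physical terms, we send plane waves through five layers. The first two layers imprint two ripples on every wave front, and the last two are designed to erase two other ripples. Each of these four layers saves volume. The middle layer exchanges one pair of ripples for the other, and the volume it costs is proportional to the largest value of the sum of the four. If the fronts are at least two-dimensional, the ripples can be placed so that their crests avoid each other well enough to leave a net saving.

\subsection{Problem 1: Flat discs in normed spaces}

A \emph{Minkowski norm} is a symmetric norm which is smooth away from the origin and whose square has a positive definite Hessian there. Equivalently, its dual unit ball has a smooth boundary of positive Gauss curvature. A \emph{Finsler metric} $F$ is a smooth family of Minkowski norms on the tangent spaces of a manifold. In particular, all our metrics are reversible. We write $|E|$ for the Lebesgue measure of a set $E$, and $\omega_n$ for that of the Euclidean unit ball of $\R^n$.

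\begin{defn}
\label{def:HT}
Let $B_x=\{\xi:\ |\xi(v)|\leq F(x,v)\text{ for all }v\}$ be the dual unit ball of~$F$ at $x$. The \emph{Holmes--Thompson volume} is the measure given in any chart by
\[
\vol(E,F)=\frac{1}{\omega_n}\int_E |B_x|\,dx.
\]
The same formula applies to a continuous family of arbitrary norms. The \emph{area} of a submanifold of a normed space is the volume of the induced family of norms.
\end{defn}

This volume is increasing in $F$ and homogeneous of degree $n$. For a Riemannian metric it is the usual volume.

Busemann~\cite{Busemann} asked whether an $n$-disc in an affine $n$-plane of a finite-dimensional normed space has the least area among orientable surfaces with the same boundary. We refer to \cite[Question~4.1]{Ivanov-ICM} for this formulation. It is pointed out there that the question is open even when the norm on the plane is Euclidean.

The answer is positive in codimension one. In higher codimension, Busemann, Ewald and Shephard~\cite{BES} found that the area integrand need not be convex. The closest earlier work is that of Burago and Ivanov~\cite{BI02}. They proved that flat $2$-discs minimize area among discs, and that minimality can fail among chains with rational coefficients. Their competitor spans a multiple of the boundary, so it does not decide Busemann's question; see also \cite[Section~3.2]{Cossarini}.

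Our first main result (Theorem~\ref{thm:flat}) gives a negative answer for every $n\geq 3$. The norm on the plane may be any Minkowski norm, and the competitor is the graph of a smooth compactly supported map.

\subsection{Problem 2: Minimal fillings}

We write $d_F$ for the distance function of a Finsler metric $F$.

\begin{defn}
A compact Finsler manifold $(M,F_0)$ with boundary is a \emph{minimal Finsler filling} if $\vol(M',F)\geq\vol(M,F_0)$ for every compact Finsler manifold $(M',F)$ with $\p M'=\p M$ and $d_F\geq d_{F_0}$ on $\p M\times\p M$.
\end{defn}

Burago and Ivanov conjectured that simple Riemannian manifolds are minimal among Riemannian fillings. This is known near the Euclidean metric~\cite{BI10}; see~\cite{HSS} for a recent result and further references. The Finsler version of the conjecture is raised in \cite[Section~4]{Ivanov-ICM}. Ivanov proved it for metrics on the $2$-disc~\cite{Ivanov-discs}. In all dimensions he proved it for competitors that are close to a given simple metric in the smooth topology~\cite{Ivanov-local}.

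Our second main result (Theorem~\ref{thm:filling}) shows that in dimensions $n\geq3$ no Finsler manifold is a minimal Finsler filling. This includes the Euclidean ball and the round hemisphere. The volume can be lowered by a change of the metric which is uniformly small and supported in any prescribed open set.

\subsection{Problem 3: Volume growth of tori}

A Finsler metric on $\R^n$ is \emph{periodic} if it is invariant under a lattice of translations, so that it is the lift of a metric on a torus.

\begin{defn}
The \emph{asymptotic volume} of a periodic metric $F$ on $\R^n$ is
\[
\operatorname{AsVol}(F)=\limsup_{r\to\infty}\ r^{-n}\vol(\{x:\ d_F(0,x)\leq r\},F).
\]
\end{defn}

Every periodic Riemannian metric satisfies $\operatorname{AsVol}\geq\omega_n$ by~\cite{BI95}. A periodic Finsler metric has a \emph{stable norm} $\|x\|_{\mathrm{st}}=\lim_{k\to\infty}d_F(0,kx)/k$. The volume growth conjecture of~\cite{BI02} states that $\operatorname{AsVol}(F)$ is at least the asymptotic volume of this norm. That paper proves the conjecture for $n=2$, and relates it to Problems~1 and~2 and to the lower semicontinuity of volume.

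Our third main result (Theorem~\ref{thm:tori}) disproves the conjecture for every $n\geq3$. It also shows that volume is not lower semicontinuous under uniform convergence of distances.

\begin{rem}
Our competitors are not Riemannian. The results do not decide the Riemannian filling conjecture, Busemann's question for the Hausdorff measure, or the case of two-dimensional surfaces with handles.
\end{rem}

\subsection{Outline of the paper}

Section~\ref{sec:flat} introduces the travel time map, states the key Proposition~\ref{prop:key}, and solves Problem~1. Sections~\ref{sec:filling} and~\ref{sec:tori} treat Problems~2 and~3. The passage from one problem to another follows the ideas of~\cite{BI02}, and we include the short proofs.

The new construction is in Section~\ref{sec:construction}. Two earlier counterexamples suggested it, although we use no result from either. One is \v{S}ver\'ak's use of a few resonant plane waves to disprove quasiconvexity~\cite{Sverak}. The other is the pentagon of Haim-Kislev and Ostrover~\cite{HKO}, which disproves Viterbo's conjecture. Lemma~\ref{lem:four} came from looking for a periodic analogue of the latter.

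\section{Non-minimality of Flat Discs}
\label{sec:flat}

Fix a Minkowski norm $\|\cdot\|$ on $\R^n$, with dual norm $\|\cdot\|_*$ and dual unit ball~$B$. A covector $\xi\in\p B$ is the travel time function of a plane wave, that is, of a source at infinity. The corresponding \emph{travel time map} is
\[
\cR\colon(\R^n,\|\cdot\|)\to\ell^\infty(\p B),\qquad \cR(x)(\xi)=\xi(x).
\]
As in~\cite{ILS}, it is a metric isometry, because the line through any two points is a ray of one of the waves:
\begin{equation}
\label{eq:isometry}
\|\cR(x)-\cR(y)\|_\infty=\sup_{\xi\in\p B}|\xi(x-y)|=\|x-y\|.
\end{equation}

\begin{defn}
Let $F$ be a Finsler metric on $\R^n$. A \emph{system of delays} for $F$ is a uniformly bounded family $(g_\xi)_{\xi\in\p B}$ of smooth functions on $\R^n$ such that
\begin{equation}
\label{eq:delay}
|\xi(v)+d_xg_\xi(v)|\leq F(x,v)\quad\text{for all }\xi\in\p B\text{ and }x,v\in\R^n.
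\end{equation}
No continuity in $\xi$ is required.
\end{defn}

Condition~\eqref{eq:delay} says that the deformed travel time map $x\mapsto(\xi(x)+g_\xi(x))_{\xi}$ does not increase $F$-lengths. Together with~\eqref{eq:isometry}, it shows that every Lipschitz curve $\gamma$ from $x$ to $y$ satisfies
\begin{equation}
\label{eq:length}
\len_F(\gamma)\geq\|x-y\|-\sup_{\xi\in\p B}|g_\xi(x)-g_\xi(y)|.
\end{equation}

We say that $F$ is \emph{$\eta$-close} to $F_0$ if $(1-\eta)F_0\leq F\leq(1+\eta)F_0$. We always take $0<\eta<\frac12$.

\begin{prop}
\label{prop:key}
Let $n\geq3$. For every $\eta$ there is a periodic Finsler metric $F$ on $\R^n$ which is $\eta$-close to $\|\cdot\|$, admits a system of delays, and for which the mean value of $x\mapsto|B_x|$ is strictly less than $|B|$.
\end{prop}

We postpone the proof to Section~\ref{sec:construction} and first draw the consequences. The following lemma confines the deformation to the open Euclidean unit ball $\Omega\subset\R^n$.

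\begin{lem}
\label{lem:local}
Let $n\geq 3$. For every $\eta$ there are a compact set $K\subset\Omega$ and a Finsler metric $F_1$ on $\R^n$ with the following properties.
\begin{enumerate}
\item The metric $F_1$ is $\eta$-close to $\|\cdot\|$ and equals $\|\cdot\|$ outside $K$.
\item It admits a system of delays supported in $K$.
\item It satisfies $\vol(\Omega,F_1)<\vol(\Omega,\|\cdot\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $F$ and $(g_\xi)$ from Proposition~\ref{prop:key}, with $\eta/2$ in place of $\eta$. Let $\vartheta|B|$ be the mean value of $|B_x|$, so that $\vartheta<1$. Choose a closed ball $\Omega_0\subset\Omega$ with
\[
\vartheta|\Omega_0|+2^n|\Omega\setminus\Omega_0|<|\Omega|.
\]
Choose $\chi,\chi_1\in C_c^\infty(\Omega;[0,1])$ such that $\chi=1$ on $\Omega_0$ and $\chi_1=1$ on the support of~$\chi$. Let $K$ be the support of $\chi_1$, and put $C=\sup_{\xi,x}|g_\xi(x)|\cdot\sup_x\|d_x\chi\|_*$. For $\delta>0$ define
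\[
\begin{split}
F_1(x,v)&=\bigl(1-\chi(x)+C\delta\chi_1(x)\bigr)\|v\|+\chi(x)F(x/\delta,v),\\
g_\xi^\delta(x)&=\delta\chi(x)g_\xi(x/\delta).
\end{split}
\]
A positive combination of Minkowski norms is a Minkowski norm, so $F_1$ is a Finsler metric. It has property~(1) when $\delta$ is small. Property~(2) follows from the identity
\[
\xi+d_xg_\xi^\delta=(1-\chi)\xi+\chi\,(\xi+d_{x/\delta}g_\xi)+\delta g_\xi(x/\delta)\,d_x\chi.
\]

For small $\delta$ we have $F_1\leq2\|\cdot\|$ everywhere, and $F_1(x,v)\leq(1+2C\delta)F(x/\delta,v)$ for $x\in\Omega_0$. The periodic functions $|B_{x/\delta}|$ converge weakly to their mean value. Hence
\[
\limsup_{\delta\to0}\vol(\Omega,F_1)\leq\frac{|B|}{\omega_n}\bigl(\vartheta|\Omega_0|+2^n|\Omega\setminus\Omega_0|\bigr)<\vol(\Omega,\|\cdot\|),
\]
which gives~(3).
\end{proof}

Finitely many of the delays, used as extra coordinates, give our first main result.

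\begin{thm}[Non-minimality of Flat Discs]
\label{thm:flat}
Let $n\geq3$, and let $\|\cdot\|$ be a Minkowski norm on $\R^n$, for example the Euclidean norm. There are an integer $m$, a norm $N$ on $\R^n\times\R^m$ with $N(v,0)=\|v\|$, and a map $g\in C_c^\infty(\Omega;\R^m)$ such that the graph
\[
\{(x,g(x)):\ x\in\overline\Omega\}
\]
has strictly smaller Holmes--Thompson area than the flat disc $\overline\Omega\times\{0\}$.
\end{thm}

\begin{proof}
Let $F_1$ and its delays $(g_\xi)$ be given by Lemma~\ref{lem:local}. Choose $\delta>0$ such that
\[
(1+2\delta)^n\vol(\Omega,F_1)<\vol(\Omega,\|\cdot\|).
\]
Choose $\xi_1,\dots,\xi_m\in\p B$ so that the sets $\Gamma_i=\{\xi\in\p B:\|\xi-\xi_i\|_*\leq\delta\}$ cover~$\p B$. Define
\[
N(v,w)=\max_{1\leq i\leq m}\ \max_{\xi\in\Gamma_i}|\xi(v)+w_i|,\qquad g=(g_{\xi_1},\dots,g_{\xi_m}).
\]
By strict convexity, $\Gamma_i$ lies in no affine hyperplane. Thus $N(v,w)=0$ forces $v=0$ and then $w=0$, so $N$ is a norm. Equation~\eqref{eq:isometry} gives $N(v,0)=\|v\|$.

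By~\eqref{eq:delay}, the norms induced on the graph satisfy
\[
N(v,d_xg(v))\leq F_1(x,v)+\delta\|v\|\leq(1+2\delta)F_1(x,v).
\]
The area of the graph is therefore at most $(1+2\delta)^n\vol(\Omega,F_1)$, whereas the flat disc has area $\vol(\Omega,\|\cdot\|)$.
\end{proof}

\section{Nonexistence of Minimal Finsler Fillings}
\label{sec:filling}

The relative saving in Lemma~\ref{lem:local} is unchanged by rescaling, and every Finsler metric is nearly flat on small scales. This leads to our second main result.

\begin{thm}[Nonexistence of Minimal Finsler Fillings]
\label{thm:filling}
Let $(M,F_0)$ be a compact connected Finsler manifold of dimension $n\geq3$, with or without boundary. Let $O$ be a nonempty open subset of its interior. For every $\eta$ there is a Finsler metric $F$ on $M$ with the following properties.
\begin{enumerate}
\item The metric $F$ is $\eta$-close to $F_0$ and equals $F_0$ outside a compact subset of~$O$.
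\item Every Lipschitz curve $\gamma$ with endpoints outside $O$ is homotopic, with fixed endpoints, to a curve $\tilde\gamma$ with $\len_{F_0}(\tilde\gamma)\leq\len_F(\gamma)$.
\item We have $\vol(M,F)<\vol(M,F_0)$.
\end{enumerate}
In particular, if $\p M\neq\emptyset$, then $(M,F_0)$ is not a minimal Finsler filling.
\end{thm}

\begin{proof}
Take a chart centered at a point of $O$, and let $\|\cdot\|=F_0(0,\cdot)$. Apply Lemma~\ref{lem:local} with $\eta/2$ in place of $\eta$. Write $\vol(\Omega,F_1)=\vartheta\vol(\Omega,\|\cdot\|)$, where $\vartheta<1$, and choose $r_0<1$ with $K\subset r_0\Omega$. Fix $\delta>0$ with $(1+\delta)^{2n}\vartheta<1$. Then take $r>0$ so small that the closure of $D=r\Omega$ lies in the chart and in $O$, and
\[
(1+\delta)^{-1}\|v\|\leq F_0(x,v)\leq(1+\delta)\|v\|\quad\text{for }x\in D.
\]
Put $D'=rr_0\Omega$, choose $\chi\in C_c^\infty(D;[0,1])$ equal to $1$ on $D'$, and define
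\[
F(x,v)=(1-\chi(x))F_0(x,v)+\chi(x)(1+\delta)F_1(x/r,v).
\]
Property~(1) holds if $\delta$ was chosen small enough.

On $D\setminus D'$ we have $F_1(x/r,v)=\|v\|$. It follows that $F(x,v)\leq(1+\delta)F_1(x/r,v)$ on all of $D$. Therefore
\[
\vol(D,F)\leq(1+\delta)^n\vartheta\vol(D,\|\cdot\|)\leq(1+\delta)^{2n}\vartheta\vol(D,F_0),
\]
and~(3) follows.

To prove~(2), consider a component of the open set $\gamma^{-1}(D')$. The corresponding arc has endpoints $x,y\in\p D'$. The rescaled delays $rg_\xi(\cdot/r)$ vanish at these points. By~\eqref{eq:length}, the $F$-length of the arc is at least $(1+\delta)\|x-y\|$, which is at least the $F_0$-length of the segment from $x$ to $y$.

Let $\tilde\gamma$ be obtained by replacing every such arc by the affinely parametrized segment. This curve is Lipschitz, and it is homotopic to $\gamma$ because $D'$ is convex. On the remaining parameter set we have $F\geq F_0$, and the velocities of the two curves agree almost everywhere. This proves~(2). In particular, $d_F\geq d_{F_0}$ on $\p M\times\p M$.
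\end{proof}

\begin{rem}
Suppose that $M$ is closed and not simply connected, and let $O$ be a small ball. By~(2), the shortest noncontractible loop does not become shorter. Hence, for $n\geq3$, no smooth Finsler metric minimizes the Holmes--Thompson volume among metrics with a given systole. This applies to the round metric of $\R P^n$, which is optimal when $n=2$ by~\cite{Ivanov-discs}.
\end{rem}

\section{Volume Growth of Finsler Tori}
\label{sec:tori}

The last of the three problems requires no localization. In this section $|x|$ denotes the Euclidean norm.

\begin{thm}[Failure of the Volume Growth Conjecture]
\label{thm:tori}
Let $n\geq3$. For every $\eta$ there are a lattice $\Gamma\subset\R^n$ and a $\Gamma$-periodic Finsler metric $F$, which is $\eta$-close to the Euclidean metric, such that
\[
\operatorname{AsVol}(F)<\omega_n\quad\text{and}\quad\operatorname{AsVol}(F)<\operatorname{AsVol}(\|\cdot\|_{\mathrm{st}}).
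\]
Moreover, the metrics $F_k(x,v)=F(kx,v)$, $k=1,2,\dots$, on $\R^n/\Gamma$ all have the same volume, and their distance functions converge uniformly to that of a flat torus of strictly larger volume.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:key} to the Euclidean norm. The volume density $|B_x|/\omega_n$ has mean value $\vartheta<1$. Since the delays are bounded, \eqref{eq:length} gives $d_F(x,y)\geq|x-y|-C$. Hence $\|x\|_{\mathrm{st}}\geq|x|$. The unit ball $S$ of the stable norm thus satisfies $|S|\leq\omega_n$, and its constant volume density $\mu$ satisfies $\mu\geq1$.

By Burago's theorem~\cite{Burago}, the difference $d_F(x,y)-\|x-y\|_{\mathrm{st}}$ is bounded on $\R^n\times\R^n$. Consequently,
\[
\operatorname{AsVol}(F)=\vartheta|S|\quad\text{and}\quad\operatorname{AsVol}(\|\cdot\|_{\mathrm{st}})=\mu|S|,
\]
which proves both inequalities. The same theorem shows that $d_{F_k}(x,y)=d_F(kx,ky)/k$ converges uniformly to $\|x-y\|_{\mathrm{st}}$, and this convergence passes to the quotient. Each $F_k$ has volume $\vartheta|\R^n/\Gamma|$, while the limit has volume $\mu|\R^n/\Gamma|$.
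\end{proof}

\section{Construction of the Deformed Travel Times}
\label{sec:construction}

It remains to prove Proposition~\ref{prop:key}. We put $d=n-1\geq2$ and $\T^d=\R^d/\Z^d$. From now on points of $\R^n$ are written as $(x,t)\in\R^d\times\R$.

We change the dual unit ball only near two opposite points, where its boundary is nearly a paraboloid. There, condition~\eqref{eq:delay} becomes a Hamilton--Jacobi inequality with $t$ as time. The geometry enters through the following four waves on $\T^2$:
\[
\begin{aligned}
\theta_1(z)&=z_1, & \sigma_1&=3,\qquad & \theta_2(z)&=2z_1+z_2+\tfrac12, & \sigma_2&=5,\\
\theta_3(z)&=z_2, & \sigma_3&=3,\qquad & \theta_4(z)&=-z_1+2z_2+\tfrac12, & \sigma_4&=5.
\end{aligned}
\]
We write $a_j=\nabla\theta_j\in\Z^2$ and $\langle y\rangle=\dist(y,\Z)$.

\begin{lem}
\label{lem:four}
For every $z\in\R^2$ we have
\[
\Phi(z):=\sum_{j=1}^4\frac{\langle\theta_j(z)\rangle^2}{\sigma_j}\leq\frac16.
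\]
\end{lem}

\begin{proof}
The lines $\{\theta_j\in\frac12+\Z\}$ cut the plane into compact convex polygons. On each of them $\Phi$ is a convex quadratic function. It therefore suffices to check the vertices, where two phases $\theta_i,\theta_j$ lie in $\frac12+\Z$. The six cases are listed below.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
\{i,j\} & z \bmod \Z^2 & (\langle\theta_1\rangle,\langle\theta_2\rangle,\langle\theta_3\rangle,\langle\theta_4\rangle) & \Phi\\ \hline
\{1,2\} & (\frac12,0) & (\frac12,\frac12,0,0) & \frac2{15}\\
\{3,4\} & (0,\frac12) & (0,0,\frac12,\frac12) & \frac2{15}\\
\{1,3\} & (\frac12,\frac12) & (\frac12,0,\frac12,0) & \frac16\\
\{1,4\} & (\frac12,\pm\frac14) & (\frac12,\frac14,\frac14,\frac12) & \frac16\\
\{2,3\} & (\pm\frac14,\frac12) & (\frac14,\frac12,\frac12,\frac14) & \frac16\\
\{2,4\} & (0,0) & (0,\frac12,0,\frac12) & \frac1{10}\\
 & \pm(\frac15,-\frac25) & (\frac15,\frac12,\frac25,\frac12) & \frac16\\
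 & \pm(\frac25,\frac15) & (\frac25,\frac12,\frac15,\frac12) & \frac16
\end{array}
\]
In every case $\Phi\leq\frac16$.
\end{proof}

Next we fix the profile of the waves. Let $h_0$ be the $1$-periodic function equal to $w(1-w)/2$ on $[0,1]$. It has mean value $\frac1{12}>\frac5{64}$, and $h_0''\geq-1$ as a distribution. We mollify it, subtract the value at $0$, and multiply by a number slightly less than~$1$. This gives a smooth $1$-periodic function $h$ with
\begin{equation}
\label{eq:h}
h(0)=0,\qquad \min h''>-1,\qquad \bar h:=\int_0^1h(w)\,dw>\frac5{64}.
\end{equation}
Fix $\kappa\in(0,1)$ and a large number $\rho_0>1$ such that
\[
kh''\geq-\kappa,\quad\text{where } k=\frac{\rho_0}{\rho_0-1}.
\]
The four ripples are the functions
\[
V_j(z)=\frac1{\sigma_j}\min_{w\in\R}\Bigl(h(w)+\frac12(w-\theta_j(z))^2\Bigr).
\]
Choosing for $w$ an integer nearest to $\theta_j(z)$ and using Lemma~\ref{lem:four}, we obtain
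\begin{equation}
\label{eq:sum}
V_1+V_2+V_3+V_4\leq\frac12\Phi\leq\frac1{12}.
\end{equation}

Below, $\nabla$ never includes the derivative in $t$, and inequalities between symmetric matrices are meant in the sense of quadratic forms.

\begin{defn}
\label{def:layer}
A \emph{layer} on a compact interval $I$ is a triple of smooth maps $Q\colon I\to\R^{2\times2}$ and $U,G\colon\T^2\times I\to\R$ with the following properties.
\begin{enumerate}
\item Near each endpoint of $I$, the maps $Q$ and $U$ do not depend on $t$, and $G=0$.
\item The derivative $Q'$ is symmetric and $Q'\geq0$. At every point $\nabla^2G$ has rank at most one, and $Q^T(\nabla^2G)Q\geq-\kappa Q'$.
\item With $U$ and its derivatives evaluated at $(z,t)$, we have
\begin{equation}
\label{eq:layer}
G(z+Q\nabla U,t)+\frac12\nabla U\cdot Q'\nabla U\leq\p_tU.
\end{equation}
\end{enumerate}
The layer \emph{goes from} the value of $(Q,U)$ at the left endpoint \emph{to} its value at the right endpoint. Its \emph{gain} is $\int_I\int_{\T^2}G\,dz\,dt$.
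\end{defn}

The matrix $Q$ itself need not be symmetric. A layer encodes the Hamiltonian $\frac12p\cdot Q'p+G(x-Qp,t)$. Property~(2) makes it convex in $p$. Property~(3) makes $c\cdot x-\frac12c\cdot Qc-U(x-Qc,t)$ a subsolution of the Hamilton--Jacobi equation for all $c\in\R^2$ at once.

Layers with matching end values can be concatenated, and their gains add. A layer can also be \emph{reversed}: the triple
\[
\bigl(-Q(-t),\ -U(z,-t),\ G(z,-t)\bigr)
\]
is a layer on $-I$ with the same gain. Indeed, each of $Q'$, $\p_tU$, $Q\nabla U$ and $Q^T(\nabla^2G)Q$ at time $t$ equals the original quantity at time $-t$.

The next lemma adds one ripple by means of the classical Hopf--Lax formula.

\begin{lem}
\label{lem:ripple}
Let $j\in\{1,2,3,4\}$. Let $Q_0$ be a matrix with $a_j\cdot Q_0a_j=-\sigma_j$, and put $\ell=Q_0^Ta_j$. Let $V\in C^\infty(\T^2)$ satisfy $\ell\cdot\nabla V=0$. Then on any compact interval there is a layer with gain $\bar h/\sigma_j$ that goes from
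\[
\Bigl(Q_0-\frac{\rho_0-1}{\sigma_j}\ell\ell^T,\ V\Bigr)\quad\text{to}\quad(Q_0,\ V+V_j).
\]
\end{lem}

\begin{proof}
We drop the index from $\theta_j$, $a_j$ and $\sigma_j$. Let $\rho(t)$ be smooth and nonincreasing, equal to $\rho_0$ near the left endpoint and to $1$ near the right one. Put $\lambda=k(\rho^{-1}-\rho_0^{-1})$. Then $\lambda$ increases from $0$ to $1$, and
\[
\rho^2\lambda'=-k\rho',\qquad 0\leq\rho\lambda=k(1-\rho/\rho_0)\leq1.
\]
Define
\[
u(y,t)=\min_{w\in\R}\Bigl(\lambda(t)h(w)+\frac{(w-y)^2}{2\rho(t)}\Bigr).
\]
By~\eqref{eq:h}, the minimized function has second derivative $\lambda h''+\rho^{-1}>0$. So the minimizer $w=w(y,t)$ is unique and smooth. The function $u$ is smooth and $1$-periodic in $y$, and differentiation gives
\begin{equation}
\label{eq:envelope}
w=y-\rho\,\p_yu,\qquad \p_tu=\lambda'h(w)-\frac12\rho'(\p_yu)^2.
\end{equation}
We set
\[
Q=Q_0-\frac{\rho-1}{\sigma}\ell\ell^T,\qquad U=V(z)+\frac{u(\theta(z),t)}{\sigma},\qquad G=\frac{\lambda'}{\sigma}h(\theta(z)).
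\]
This triple has property~(1), the stated end values, and gain $\bar h/\sigma$.

Since $\ell\cdot a=-\sigma$, we have
\[
Q^Ta=\rho\ell,\qquad Q'=-\frac{\rho'}{\sigma}\ell\ell^T\geq0,\qquad \ell\cdot\nabla U=-\p_yu.
\]
The matrix $\nabla^2G$ is a multiple of $aa^T$, and
\[
Q^T(\nabla^2G)Q=\frac{\rho^2\lambda'}{\sigma}h''(\theta)\,\ell\ell^T=kh''(\theta)\,Q'\geq-\kappa Q'.
\]
This is property~(2). Finally, with $y=\theta(z)$ we have
\[
\theta(z+Q\nabla U)=y+\rho\,\ell\cdot\nabla U=y-\rho\,\p_yu=w.
\]
Hence the left side of~\eqref{eq:layer} equals $\sigma^{-1}\bigl(\lambda'h(w)-\frac12\rho'(\p_yu)^2\bigr)$. By~\eqref{eq:envelope}, this is $\p_tU$.
\end{proof}

\begin{lem}
\label{lem:cycle}
There is a layer on $[0,1]$ with positive gain and with $U=0$ at both endpoints.
\end{lem}

\begin{proof}
Consider the matrix
\[
Q_*=\begin{pmatrix}-3&-4\\6&3\end{pmatrix}.
\]
It maps $a_1,a_2,a_3,a_4$ to $(-3,6)$, $(-10,15)$, $(-4,3)$, $(-5,0)$, respectively. Thus
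\begin{equation}
\label{eq:matrix}
\begin{aligned}
a_1\cdot Q_*a_1&=-3, & a_2\cdot Q_*a_2&=-5, & a_2\cdot Q_*a_1&=0,\\
a_4\cdot Q_*a_4&=5, & a_3\cdot Q_*a_3&=3, & a_3\cdot Q_*a_4&=0.
\end{aligned}
\end{equation}

Apply Lemma~\ref{lem:ripple} with $j=2$, $Q_0=Q_*$ and $V=V_1$. This is permitted because $\ell\cdot a_1=a_2\cdot Q_*a_1=0$. We obtain a layer from $(Q_1,V_1)$ to $(Q_*,V_1+V_2)$, where $Q_1-Q_*$ is a multiple of $\ell\ell^T$. In particular $a_1\cdot Q_1a_1=-3$, so the lemma applies again with $j=1$, $Q_0=Q_1$ and $V=0$. The concatenation of these two layers starts with $U=0$ and ends at $(Q_*,V_1+V_2)$. Its gain is $(\frac13+\frac15)\bar h$.

By the second row of~\eqref{eq:matrix}, the same argument works with $-Q_*$ in place of $Q_*$ and the indices $4,3$ in place of $1,2$. It gives a layer that starts with $U=0$ and ends at $(-Q_*,V_3+V_4)$. The reversal of this layer starts at $(Q_*,-V_3-V_4)$ and ends with $U=0$. Its gain is also $(\frac13+\frac15)\bar h$.

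To join the two parts, let $\tau(t)$ be smooth and nondecreasing, equal to $0$ near the left endpoint of an interval and to $1$ near the right one. Put
\[
Q=Q_*,\qquad U=(1-\tau)(V_1+V_2)-\tau(V_3+V_4),\qquad G=-\frac{\tau'}{12}.
\]
Here $Q'=0$, and $\p_tU=-\tau'\sum_jV_j\geq G$ by~\eqref{eq:sum}. So this is a layer with gain $-\frac1{12}$.

We place the five layers on consecutive intervals of length $\frac15$. By~\eqref{eq:h}, the total gain is
\[
\frac{16}{15}\,\bar h-\frac1{12}>\frac{16}{15}\cdot\frac5{64}-\frac1{12}=0.\qedhere
\]
\end{proof}

We now make the Hamiltonian strictly convex, and equal to a fixed quadratic form for large momenta.

\begin{lem}
\label{lem:hamiltonian}
Let $d\geq2$. There are a positive definite symmetric $d\times d$ matrix $A$ and a function $W=W(x,p,t)\in C_c^\infty(\T^d\times\R^d\times\T)$ such that
\begin{equation}
\label{eq:W}
A+\nabla_p^2W>0\quad\text{and}\quad\int W\,dx\,dp\,dt>0.
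\end{equation}
Moreover, there are functions $\varphi_c\in C^\infty(\T^d\times\T)$, bounded in $C^1$ uniformly in $c\in\R^d$, such that
\begin{equation}
\label{eq:HJ}
\p_t\varphi_c+\frac12p\cdot Ap+W(x,p,t)\leq\frac12c\cdot Ac\quad\text{at }p=c+\nabla\varphi_c(x,t).
\end{equation}
\end{lem}

\begin{proof}
Let $(Q,U,G)$ be the layer of Lemma~\ref{lem:cycle}, and let $\gamma>0$ be its gain. We extend $Q$ by zeros to a $d\times d$ matrix. We regard $U$ and $G$ as functions on $\T^d\times[0,1]$ that do not depend on the last $d-2$ coordinates.

\emph{Step 1: Strict convexity.} For small $\alpha>0$ put
\[
\hat Q=Q+\alpha t\,\mathrm{Id},\qquad \hat G=G-\gamma/2.
\]
This changes the left side of~\eqref{eq:layer} by $-\gamma/2+O(\alpha)$, uniformly on $\T^d\times[0,1]$. So \eqref{eq:layer} holds for $(\hat Q,U,\hat G)$ when $\alpha$ is small.

At each point the quadratic form $E=\nabla^2G$ is semidefinite, since its rank is at most one. If $E\geq0$, then $\hat Q'+\hat Q^TE\hat Q\geq\alpha\,\mathrm{Id}$. If $E\leq0$, then concavity gives
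\[
E(\hat Qv)\geq\frac{E(Qv)}{\kappa}+\frac{E(\alpha tv)}{1-\kappa}\geq-v\cdot Q'v-C\alpha^2|v|^2,
\]
with $C$ independent of the point and of $\alpha$. We may therefore fix $\alpha$ so that, in addition,
\begin{equation}
\label{eq:strict}
\hat Q'\geq\alpha\,\mathrm{Id}\quad\text{and}\quad\hat Q'+\hat Q^T(\nabla^2\hat G)\hat Q\geq\frac\alpha2\,\mathrm{Id}.
\end{equation}
We set $A=\int_0^1\hat Q'\,dt\geq\alpha\,\mathrm{Id}$.

\emph{Step 2: Cutting off the oscillating term.} Choose smooth functions $\zeta,\beta\colon\R\to[0,1]$ as follows. Let $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. Let $\beta=1$ on $[0,1]$, with support in $(-1,2)$. Put $C_0=\sup|\hat G|$. For $L\geq1+\sup|\nabla U|$ and $R\geq2L$ define
\[
W_1(x,p,t)=\zeta\Bigl(\frac{|p|-R}{L}\Bigr)\hat G(x-\hat Q(t)p,t)-C_0\,\beta\Bigl(\frac{|p|-R}{L}\Bigr).
\]
Then $W_1=0$ for $|p|\geq R+2L$, and
\begin{equation}
\label{eq:W1}
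W_1\leq\hat G(x-\hat Qp,t)\ \text{ for }|p|\leq R+L,\qquad W_1\leq0\ \text{ for }|p|\geq R.
\end{equation}

The two cutoff factors are constant for $|p|\leq L$, so their first and second derivatives are $O(1/L)$ uniformly in $R$. Hence $\nabla_p^2W_1=\zeta\,\hat Q^T(\nabla^2\hat G)\hat Q+O(1/L)$. By~\eqref{eq:strict} we can fix $L$ so that $\hat Q'+\nabla_p^2W_1>0$ for every $R\geq2L$. Furthermore,
\[
\int W_1\,dx\,dp\,dt\geq\omega_d\Bigl(\frac\gamma2R^d-C_0\bigl((R+2L)^d-(R-L)^d\bigr)\Bigr).
\]
We fix $R$ so large that the right side is positive.

\emph{Step 3: Cutting off the quadratic term.} For large $\Lambda$ let
\[
\chi(p)=\zeta\Bigl(\frac1\Lambda\log\frac{|p|}{R+2L}\Bigr),\qquad W_2(p,t)=\frac12\chi(p)\,p\cdot(\hat Q'(t)-A)p,
\]
with $\chi(0)=1$, and put $W=W_1+W_2$. For $|p|\leq R+2L$ we have
\begin{equation}
\label{eq:W2}
\frac12p\cdot Ap+W_2(p,t)=\frac12p\cdot\hat Q'p,
\end{equation}
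so that $A+\nabla_p^2W>0$ there by Step~2. For larger $|p|$ we use the estimate $|p||\nabla\chi|+|p|^2|\nabla^2\chi|=O(1/\Lambda)$, which gives
\[
A+\nabla_p^2W=(1-\chi)A+\chi\hat Q'+O(1/\Lambda).
\]
This is positive definite when $\Lambda$ is large. Since $\int_0^1W_2\,dt=0$, we have proved~\eqref{eq:W}.

Near $t=0$ and near $t=1$ we have $\hat Q'=\alpha\,\mathrm{Id}$, $\hat G=-\gamma/2$ and $U=0$. Thus $W$ extends smoothly and periodically in $t$.

\emph{Step 4: The subsolutions.} Define
\[
\varphi_c(x,t)=-\int_0^tW_2(c,s)\,ds-
\begin{cases}
U(x-\hat Q(t)c,t),&|c|\leq R,\\
0,&|c|>R.
\end{cases}
\]
These functions also extend smoothly and periodically in $t$, and they are uniformly bounded in $C^1$.

If $|c|>R$, then $p=c$, and~\eqref{eq:HJ} reduces to $W_1(x,c,t)\leq0$. This holds by~\eqref{eq:W1}.

If $|c|\leq R$, put $z=x-\hat Qc$. Then $p=c-\nabla U(z,t)$ satisfies $|p|\leq R+L$ and $x-\hat Qp=z+\hat Q\nabla U$. By~\eqref{eq:W2} and~\eqref{eq:W1}, the left side of~\eqref{eq:HJ} minus the right side equals
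\[
\begin{split}
&\nabla U\cdot\hat Q'c-\p_tU+\frac12p\cdot\hat Q'p-\frac12c\cdot\hat Q'c+W_1(x,p,t)\\
&\qquad\leq-\p_tU+\frac12\nabla U\cdot\hat Q'\nabla U+\hat G(z+\hat Q\nabla U,t).
\end{split}
\]
The last expression is nonpositive by Step~1.
\end{proof}

We finish by transplanting $W$ onto the boundary of the dual unit ball.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $A$, $W$ and $\varphi_c$ be as in Lemma~\ref{lem:hamiltonian}. Choose $R_0$ such that $W=0$ for $|p|\geq R_0$. Choose a nonnegative $\psi\in C_c^\infty(\R^d)$ that equals $1$ for $|p|\leq R_0+\sup_c\|\nabla\varphi_c\|_\infty$. Fix $\nu>0$ so small that
\[
\tilde W(x,p,t)=W(x,p,t)-\nu\psi(p)
\]
still satisfies~\eqref{eq:W}. Note that $\tilde W\leq0$ for $|p|\geq R_0$.

Write covectors as $(p,q)\in\R^d\times\R$. Since $B$ is convex and symmetric, it has the form
\[
B=\{(p,q):\ p\in P,\ -b(-p)\leq q\leq b(p)\},
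\]
where $P\subset\R^d$ is a symmetric convex body and $b$ is concave. In the interior of $P$ the function $b$ is smooth and $\nabla^2b<0$. The proposition is invariant under linear changes of coordinates, so we may assume that
\[
b(0)=1,\qquad\nabla b(0)=0,\qquad\nabla^2b(0)=-A.
\]

For small $\eps>0$ define
\[
\begin{split}
b_\eps(x,p,t)&=b(p)-\eps^2\tilde W(x/\eps,p/\eps,t),\\
B_{(x,t)}&=\{(p,q):\ p\in P,\ -b_\eps(x,-p,t)\leq q\leq b_\eps(x,p,t)\}.
\end{split}
\]
The functions $b_\eps$ and $b$ differ only for $|p|=O(\eps)$, and there
\[
\nabla_p^2b_\eps=-(A+\nabla_p^2\tilde W)+O(\eps)<0.
\]
Hence, for small $\eps$, the sets $B_{(x,t)}$ form a smooth family of symmetric convex bodies with smooth boundaries of positive Gauss curvature. They are the dual unit balls of a Finsler metric $F$, which is periodic with respect to $\eps\Z^d\times\Z$. As $\eps\to0$, the bodies converge uniformly to $B$, so $F$ is $\eta$-close to $\|\cdot\|$ for small $\eps$. The mean value of $|B_{(x,t)}|$ is
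\[
|B|-2\eps^{d+2}\int\tilde W\,dx\,dp\,dt<|B|.
\]

It remains to find the delays. Condition~\eqref{eq:delay} means that $\xi+d_{(x,t)}g_\xi\in B_{(x,t)}$ at every point. If $\xi=(p,q)\in\p B$ and $|p|\geq\eps R_0$, then $b_\eps(x,\pm p,t)\geq b(\pm p)$, and we take $g_\xi=0$. Every other point of $\p B$ is of the form $\pm\xi_c$, where $\xi_c=(\eps c,b(\eps c))$ and $|c|<R_0$. For these points we take
\[
g_{\pm\xi_c}(x,t)=\pm\eps^2\varphi_c(x/\eps,t).
\]
By symmetry it suffices to treat the plus sign. Evaluate the derivatives of $\varphi_c$ at $(x/\eps,t)$, and put $p=c+\nabla\varphi_c$. Then
\[
\xi_c+dg_{\xi_c}=\bigl(\eps p,\ b(\eps c)+\eps^2\p_t\varphi_c\bigr).
\]
This covector is close to $(0,1)$. So $\eps p\in P$, and the lower bound in the definition of $B_{(x,t)}$ is satisfied. For the upper bound we use Taylor's formula, the equality $\psi(p)=1$, and~\eqref{eq:HJ}:
\[
\begin{split}
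&b(\eps c)+\eps^2\p_t\varphi_c-b_\eps(x,\eps p,t)\\
&\qquad=\eps^2\Bigl(\p_t\varphi_c+\frac12p\cdot Ap-\frac12c\cdot Ac+W(x/\eps,p,t)-\nu\Bigr)+O(\eps^3)\\
&\qquad\leq-\nu\eps^2+O(\eps^3).
\end{split}
\]
The error term is uniform because $c$ and $p$ are bounded, so the expression is negative for small $\eps$. The functions $g_\xi$ are smooth and uniformly bounded. They therefore form a system of delays for $F$.
\end{proof}

\end{document}
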